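\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{parskip,amsmath,amsthm,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hF}{\widehat F}

\title{Constrained Forests: A Better-Than-2 Approximation\\ for Every Proper Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a constrained forest problem, we are given a graph with edge costs and a proper $0$--$1$ function on its vertex sets; we want a cheapest edge set that crosses every set of value $1$. Goemans and Williamson (SODA 1992) gave a $2$-approximation for the whole class. The factor $2$ was recently beaten for one member, Steiner Forest, but it has remained the best bound for the class, and even for point-to-point connection.

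We give a randomized $(2-\delta_0)$-approximation for every proper function, where $\delta_0>0$ is an absolute constant. We start from the extended moat growing and the win-win analysis that Gupta and Traub use for Steiner Forest. A proper function does not say which vertices must be connected, so we extend a moat only when we have evidence that the optimum crosses it. The evidence is the failure of a new algorithm for improving a single tree.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with non-negative edge costs $c$. A function $f\colon 2^V\to\{0,1\}$ is \emph{proper} if $f(V)=0$, $f(S)=f(V\setminus S)$, and $f(A\cup B)\le\max\{f(A),f(B)\}$ for disjoint $A,B$. The \emph{constrained forest problem} asks for a cheapest edge set that has an edge leaving every $S$ with $f(S)=1$. We access $f$ through a value oracle.

Steiner Forest and $T$-joins are of this form. So is the non-fixed point-to-point connection problem, in which every component must contain as many sources as destinations. More generally, the vertices may carry charges from an abelian group that must sum to zero in each component. This includes forests whose component sizes are multiples of a given number.

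Goemans and Williamson~\cite{GW95}, generalizing work of Agrawal, Klein, and Ravi~\cite{AKR95}, gave a $2$-approximation for all these problems. For Steiner Forest, Ahmadi, Gholami, Hajiaghayi, Jabbarzade, and Mahdavi~\cite{AGHJM25} broke this barrier, and Gupta and Traub~\cite{GT25} obtained the ratio $1.994$ with a simpler argument. To our knowledge, no ratio below $2$ was known for general proper functions, or for point-to-point connection (see the recent account in~\cite{ZX26}). We show that the barrier can be broken for the entire class.

\begin{theorem}\label{thm:main}
There are an absolute constant $\delta_0>0$ and a randomized polynomial-time algorithm that, for every proper function, finds with high probability a solution of cost at most $(2-\delta_0)$ times the optimum.
\end{theorem}

The constant $\delta_0$ is extremely small, and the exponent of the running time is a very large constant. We do not try to optimize either.

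\subsection{Our Techniques}

The approach of~\cite{GT25}, which builds on~\cite{AGHJM25}, lets moats grow a little longer than necessary. If the optimum crosses the additional moats, it crosses them twice, and the lower bound improves. Otherwise the optimum is aligned with the moats, and one profits from contracting improving components or autarkic pairs.

For Steiner Forest, the demands tell us which moats belong together. A proper function gives no such information. Consider a $T$-join on a path with $2n$ terminals. Any two neighbors form a feasible component, but if we join the wrong $n-1$ pairs, we must then connect the two ends, and we save nothing. We use three ideas to deal with this.

\medskip\textbf{Tested Extensions:} Before a moat stops growing, we try to improve its tree. We extend the moat only if this fails. Failure nearly certifies that the optimum crosses the moat, so almost none of the extension is wasted. This reduces the problem to improving one tree that costs about twice the optimum for its own vertices.

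\medskip\textbf{Peeling:} To improve a tree, we go through the distance scales from small to large. At each scale we cut the tree into blocks. If a block can be bypassed by a cheap link, we try to solve it again by dynamic programming, and otherwise contract it. The contractions keep the small scales simple enough for the dynamic program at the larger scales. Peeling succeeds unless almost all connections of the optimum run between different blocks.

\medskip\textbf{Twins:} In that remaining case, the optimum either has improving components as in~\cite{GT25}, or consists almost entirely of pairs of moats of equal radius. These \emph{twins} take the place of autarkic pairs. We cannot identify them, but we can find some nearly perfect matching of such moats and build new trees around it. Even if the matching is wrong, peeling succeeds on the new trees.

\medskip\textbf{Plan for the Paper:} Section~\ref{sec:moats} sets up moats and states the result on single trees. Section~\ref{sec:tested} describes the tested extensions. Section~\ref{sec:peeling} develops peeling, and Sections~\ref{sec:twins} and~\ref{sec:matching} use it to prove the result on single trees. Section~\ref{sec:ratio} derives Theorem~\ref{thm:main}. The dynamic program is in the Appendix.

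\subsection{Related Work}

Jain's iterative rounding~\cite{Jain01} gives another $2$-approximation for proper functions. Coupette, Montaseri, and Lenzen~\cite{CML25} obtain $2+\eps$ in several other models of computation. For integer charges of total zero, the ratio $2$ appears in~\cite{HKKN11}. When components only need non-negative charge, the function is not proper, and Zhao and Xiao~\cite{ZX26} give an $(8+\eps)$-approximation. For the different class of downward monotone functions, a $3/2$-approximation is known~\cite{CDW15}.

The extension of moats by a budget is from~\cite{AGHJM25}. The submodular gain of a contraction is from~\cite{GT25}, who adapt Zelikovsky's relative greedy algorithm~\cite{Zel96}. Moves that add one edge and remove many were used for Steiner Forest by Gro{\ss} et al.~\cite{GGKMSSV18}. We also use the prize-collecting clustering of Bateni, Hajiaghayi, and Marx~\cite{BHM11}, and a theorem on treedepth of Dvo\v{r}\'ak and Sereni~\cite{DS20}.

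\subsection{Notation and Basic Definitions}

A set $S$ is \emph{null} if $f(S)=0$. Null sets are closed under disjoint unions, complements, and the removal of null subsets. An edge set is feasible exactly if its components are null. A \emph{terminal} is a vertex $v$ with $f(\{v\})=1$. Whether a set is null depends only on its terminals.

For a null set $Q$, a \emph{solution for $Q$} is an edge set whose components meet $Q$ in null sets, and $\OPT(Q)$ is the least cost of one. Solutions for disjoint null sets together form a solution for their union. We write $\OPT$ for a fixed optimal solution of the whole instance, and $d$ for distance.

A \emph{hyperedge} $e$ is a vertex set, and $\cost(e)$ is the cost of a cheapest Steiner tree on it. This can be computed when $|e|$ is constant~\cite{DW71}. By Borchers and Du~\cite{BD97}, $Q$ has a solution made of hyperedges of at most $k$ terminals each, of total cost at most $(1+1/\lfloor\log_2k\rfloor)\OPT(Q)$.

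Using the $2$-approximation to choose a scale, we round the costs up to polynomially bounded positive integers and subdivide the edges. At an arbitrarily small loss, we may thus assume that all edges have cost $1$, and that distinct terminals are farther apart than any given constant.

We often use random scales $\lambda_j=\Delta^{j+U}$, with $U$ uniform in $[0,1]$. For every function $g\ge0$,
\begin{equation}\label{eq:shift}
\E\sum_j\lambda_j\,g(\lambda_j)\ \le\ \frac1{\ln\Delta}\int_0^\infty g(t)\,dt .
\end{equation}
All constants hidden by $O(\cdot)$ are absolute.

\section{Moats and Pruning}\label{sec:moats}

\begin{definition}[Hierarchy]
A \emph{hierarchy} is a forest whose edges have times. Its \emph{parts} at time $t$ are the components formed by the edges of time at most $t$. Some parts are \emph{active}; they form the set $\cA^t$. An inactive part $D$ is \emph{dead}. It stays dead until it is merged, and $t_D$ is the time of its death. Eventually all parts are dead. A part that is created at time $t$, or is active just before $t$, must contain a vertex that lies in active parts throughout $[0,t)$.
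\end{definition}

A \emph{moat} is a pair $(S,t)$ with $S\in\cA^t$. The \emph{mass} of a family of moats is the integral over $t$ of its number of members at time $t$. The total mass is $y=\int|\cA^t|\,dt$. The hierarchy is \emph{tight} if each of its edges costs exactly the mass of the moats it crosses.

An \emph{anchor} is a vertex $x$ with a time $t_x$. A dead set is \emph{exempt} if it contains an anchor $x$ and is merged by time $t_x$. To \emph{prune} a hierarchy, repeatedly delete an edge that is the only remaining edge leaving a non-exempt dead set. The result is the largest subforest with no such edge, so it can only grow when anchors are added. A non-exempt dead set that no remaining edge leaves is \emph{detached}. The \emph{core} of a part is the part minus its detached proper subsets.

\begin{lemma}[Pruning]\label{lem:prune}
\begin{enumerate}[label=(\alph*),nosep]
\item Cores are connected in the pruned forest, whose components are the cores of the detached sets. If all dead sets are null, a part is null exactly if its core is.
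\item Let $C$ be the core of a detached set $D$. Say that $C$ \emph{owns} the moats $(S,t)$ with $S\cap C\ne\emptyset$ and $t<t_D$. Every moat has exactly one owner. If $C$ owns $n_t$ moats at time $t<t_D$, its edges cross them at most $2n_t-2+|\{\text{anchors }x\in C: t_x>t\}|$ times.
\end{enumerate}
In a tight hierarchy, a component $C$ that owns mass $y(C)$ therefore satisfies
\begin{equation}\label{eq:forest}
c(C)\ \le\ 2y(C)-2t_D+\sum_{\text{anchors }x\in C}t_x .
\end{equation}
\end{lemma}

\begin{proof}
Let $u,v$ be in the core of $S$, and suppose that an edge on their path is deleted. The first such edge was the only one leaving a dead set $D$, so $D$ contains exactly one of $u,v$. Then $D$ is a detached proper subset of $S$, a contradiction. The rest of (a) follows.

The owner of $(S,t)$ is the core of the smallest detached set containing $S$. It contains every vertex of $S$ that has always been active. At a time $t<t_D$, contracting the parts turns $C$ into a tree, whose degrees sum to twice the number of nodes minus $2$. A dead node has degree at least $2$ unless it is exempt. In that case it has degree at least $1$ and contains an anchor $x\in C$ with $t_x>t$.
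\end{proof}

We will also \emph{coarsen} hierarchies. We identify some vertices, or add edges that join two parts active at the edge's time. We then scan all edges in order of time and discard those that close cycles. A new part is a union of old parts, and it is active if one of them is. The result is a hierarchy. At any time, a retained edge crosses at least as many new moats as old ones.

\begin{definition}[Regular Tree]
Let $T$ be a tree with unit edges on a null set $Q$, in a graph with arbitrary costs. Suppose $T$ carries a tight hierarchy whose dead sets are null. Suppose also that its moats are extended to the vertices outside $Q$, so that every edge of the graph costs at least the mass of the moats it crosses. We call $T$ \emph{$\delta$-regular} if
\begin{enumerate}[label=(\roman*),nosep]
\item the terminals in $Q$ are more than $1/\delta$ apart,
\item the number of dead parts of degree $1$ in $T$ has integral at most $\delta y$, and
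\item the null moats have mass at most $\delta y$.
\end{enumerate}
\end{definition}

\begin{theorem}[Improving a Tree]\label{thm:tree}
There are a constant $\delta\in(0,1)$ and a randomized polynomial-time algorithm with the following property. Given a $\delta$-regular tree with $\OPT(Q)\le(1+\delta)y$, it finds with high probability a solution for $Q$ of cost at most $(2-\delta)y$.
\end{theorem}

\section{The Tested Moat-Growing Algorithm}\label{sec:tested}

Take $\delta$ from Theorem~\ref{thm:tree}. Choose constants $\mu,\ \zeta,\ 1/K,\ \theta,\ \xi$ in this order, each sufficiently small in terms of $\delta$ and the earlier ones. Put $\eps=\xi/100$ and $\kappa=\eps K<1$.

Initially the terminals are active and the other vertices are dead. Active parts grow at unit rate, and edges that become tight between different parts are added one at a time. This gives a tight hierarchy. Let $\hF$ be its pruned forest with respect to the anchors placed so far. This forest only grows, and each edge receives a \emph{budget} $\xi$ when it enters $\hF$. Each part has a \emph{deadline}, initially $0$; a merged part inherits the latest one.

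Whenever a part $W$ is created, reaches its deadline, or runs out of budget, say at time $t$, we do the following.

\begin{enumerate}[label=(\arabic*)]
\item While the tight path from some $x\in W$ to the core of $W$ has more than $t/\zeta$ edges outside $\hF$, make $x$ an anchor with $t_x=t$. This adds the path to $\hF$.
\item If $W$ is not null, or its deadline is later than $t$, it keeps growing.
\item Otherwise, if the unsealed moats inside $W$ have mass at least $Kt$, we \emph{seal} them and set the deadline to $(1+\kappa)t$. The part keeps growing.
\item Otherwise, we \emph{test} $W$ as described below. If it is \emph{insured} or \emph{improvable}, it dies.
\item Otherwise the test has \emph{failed}. If the edges in the core of $W$ have budget left, $W$ keeps growing and spends it at unit rate. If not, $W$ dies \emph{exhausted}.
\end{enumerate}

\textbf{The Test:} While some vertex has a tight path of length more than $6t/\delta$ to the core of $W$, make it a temporary anchor with time $t$. The resulting core is the \emph{test tree} $T_W$. The maximal detached proper subsets of $W$ are its \emph{children}. Let $y_W$ be the mass of the moats so far that meet $T_W$. The temporary anchors are then removed.

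We call $W$ \emph{insured} if $t+\sum_{\text{children }D}t_D\ge\theta y_W$. Let $G_W$ be $G$ with the cost of the edges of $\hF$ inside children reduced to $\mu$. We call $W$ \emph{improvable} if the algorithm of Theorem~\ref{thm:tree}, run on $T_W$ in $G_W$, returns a solution of cost at most $(2-\delta)y_W$.

\subsection{Properties of the Tested Algorithm}

There are $O(|V|)$ events, since each merge is followed by at most a constant number of others in the same part. All dead sets are null. We assume from now on that no call to Theorem~\ref{thm:tree} errs.

A permanent anchor adds more than $t_x/\zeta$ edges to $\hF$. So by \eqref{eq:forest}, $c(\hF)\le3y$, and the times of the permanent anchors sum to at most $3\zeta y$. The total spending is at most $3\xi y$. The moats that grow before their deadline have mass at most $\kappa y/K=\eps y$. Hence all null moats together have mass at most $4\xi y$.

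Likewise, the times of the anchors in $T_W$ sum to at most $(\zeta+\delta/6)\,c(T_W)$. This gives $c(T_W)\le3y_W$, and $T_W$ satisfies every condition of $\delta$-regularity except possibly (iii). Note that no moat meeting $T_W$ is crossed by a discounted edge.

Let $X$, the \emph{excess}, be $c(\OPT)$ minus the mass of the non-null moats. Write $\deg(S)$ for the number of edges of $\OPT$ leaving $S$. The \emph{unpaid length} of an edge is its cost minus the mass it crosses. Every non-null moat is crossed by $\OPT$, so any family $\mathcal M$ of moats satisfies
\begin{equation}\label{eq:excess}
\int_{\mathcal M}\deg\ +\ (\text{unpaid length of }\OPT)\ \le\ \operatorname{mass}(\mathcal M)+X .
\end{equation}

\subsection{Little Budget is Wasted}

Call a set \emph{closed} if no edge of $\OPT$ leaves it.

\begin{lemma}[Small Waste]\label{lem:waste}
If $X\le10\xi y$, then closed parts spend at most $\eps y$ in total.
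\end{lemma}

\begin{proof}
\emph{A disjoint family.} Go through the failed tests of closed parts from latest to earliest. Put $W$ into $\cW$ unless it meets the test tree of a member chosen before, in which case that tree contains the core of $W$. Let $t_W$ be the time of the test. The test trees of $\cW$ are disjoint, and closed parts spend at most $3\xi\sum_{\cW}y_W$. So it suffices to show that $\sum_{\cW}y_W\le y/300$.

Let $\OPT_W$ be the optimum for $V(T_W)$ in $G_W$. Since the test failed, either (iii) is violated or $\OPT_W>(1+\delta)y_W$. Hence
\begin{equation}\label{eq:failed}
\delta\sum_{\cW}y_W\ \le\ 4\xi y+\sum_{\cW}(\OPT_W-y_W)^+ .
\end{equation}
The \emph{holes} of $W$ are the maximal members of $\cW$ properly inside it. They lie in children of $W$. Let $R_W$ be $W$ minus its holes. The sets $R_W$ are disjoint and closed. A moat or anchor \emph{belongs} to the earliest member of $\cW$ that contains it and is not earlier than it.

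\emph{Shields.} Consider the grid of times $(1+\kappa)^{i+U}$. A \emph{guard} is a moat $(S,\tau)$ at a grid time before its deadline. By \eqref{eq:shift} and \eqref{eq:excess}, we can fix $U$ so that
\[
N:=\sum_{\text{guards}}\tau\deg(S)\ \le\ \frac2\kappa(\eps y+X)\ =\ O(y/K).
\]
The \emph{shields} of $W$ are the maximal guards that lie in a child but not in a hole, each taken at its latest time. Let $N_W$ be their contribution to $N$, so $\sum N_W\le N$. A moat in a child $D$ that was sealed before $D$ died lies in a guard inside $D$. The other moats in the children have mass at most $K\sum_Dt_D\le K\theta y_W$, because $W$ is not insured.

\emph{A solution for $V(T_W)$.} Let $Z$ consist of the edges of $\hF$ inside the children and some tight paths. For each edge of $\OPT$ that leaves a shield $(S,\tau)$, we take the path from its end in $S$ to the core of $S$ at time $\tau$. Let $Z'$ be a minimal subforest of $Z$ that connects the same pairs of vertices of $R_W$. Let $Y$ consist of $Z'$ and the edges of $\OPT$ in $R_W$ that are not inside a shield.

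The components of $Y\cup Z$ and of $Y$ induce the same partition of $R_W$. We claim that its classes are null. At time $\tau$, a shield consists of its core and of cores of detached sets. Each of the latter is connected in $Z$, and its trace on $R_W$ is null by Lemma~\ref{lem:prune}(a). Move all these traces to the class of the shield's core. Now no edge of $\OPT$ joins two classes, so the classes are null. We only moved null sets, so they were null before.

The same argument about traces applies to every tree of $\hF$ in a child. Removing these traces from $R_W$ leaves $V(T_W)$. So $Y$ is a solution for $V(T_W)$.

\emph{Its cost.} The edges of $\OPT$ in $Y$ cross only moats that belong to $W$. The moats inside shields account for at most $N_W$ of their length, and the others have mass at most $(1+K\theta)y_W$. By rule (1), the tight paths have at most $N_W/\zeta$ edges outside $\hF$. Applying \eqref{eq:excess} to all $W$ at once gives
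\begin{equation}\label{eq:spill}
\sum_{\cW}(\OPT_W-y_W)^+\ \le\ K\theta y+X+(1+1/\zeta)N+\mu\sum_{\cW}|Z'\cap\hF| .
\end{equation}

It remains to bound the last sum. An edge lies inside $W$ and in none of its holes for at most one $W$, so such edges contribute at most $3y$. Inside a hole $H$, the forest $Z'$ only connects ends of edges of $Z$ leaving $H$. Each vertex of $H$ is within $6t_H/\delta$ of $T_H$ along tight edges. So $Z'$ has at most $c(T_H)+6t_H\deg_Z(H)/\delta$ edges in $H$.

Fix a time $\tau<t_W$. Contract the holes with $t_H>\tau$, and the parts at time $\tau$ not inside these holes. Then $Z$ becomes a forest, so $\sum_{t_H>\tau}(\deg_Z(H)-2)$ is at most the number of its other leaves. Such a leaf is one of the following:
\begin{itemize}[nosep]
\item a moat that belongs to $W$;
\item an exempt dead part, which contains an anchor $x$ that belongs to $W$ and has $t_x>\tau$;
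\item a part containing an end of one of the tight paths, for a shield later than $\tau$.
\end{itemize}
Integrate over $\tau$, sum over $W$, and use $t_H\le y_H$. This gives $\sum t_H\deg_Z(H)\le2y+y+3\zeta y+2N=O(y)$.

The right side of \eqref{eq:spill} is therefore $O\big(K\theta+\xi+1/(K\zeta)+\mu/\delta\big)y$. By \eqref{eq:failed} and our choice of constants, $\sum_{\cW}y_W\le y/300$.
\end{proof}

\section{Peeling a Tree}\label{sec:peeling}

We now begin the proof of Theorem~\ref{thm:tree}. Let $L$ be a large integer, and set
\[
\nu=1/L,\qquad k=2^L,\qquad \Delta=\lceil e^{kL^6}\rceil,\qquad q=\Delta^{-3}.
\]
The input is a tree $T$ on a null set $Q$. Its edges have length at most $1$, and its terminals are more than $\Delta$ apart. By splitting vertices with edges of length and time $0$, we assume that its degrees are at most $3$. We write $T[e]$ for the subtree spanned by a set $e$. The algorithm runs in stages $j=1,2,\dots$, with
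\[
\lambda_j=\Delta^{j+U},\qquad z_j=L^2\lambda_j,\qquad b_j=20L^2z_j,\qquad \rho_j=2b_{j-1}\le\lambda_j .
\]

\subsection{Blocks and Replacements}

\textbf{The State:} The set $Q$ is partitioned into \emph{hubs}, initially singletons. An edge of $T$ is \emph{spent} if both its ends lie in one hub. Every other edge is either \emph{fresh} or \emph{cut}. The fresh edges always form a tree on the hubs, and buying one merges two hubs. The \emph{weight} $w$ of a subgraph is the length of its fresh edges.

We also partition $Q$ into \emph{kernels} (one inside each hub), \emph{finished} sets, and \emph{pending} sets. Each of these is connected by the edges bought so far. Finished sets are null, pending sets are connected to a kernel, and fresh edges join kernels. Hence buying all fresh edges always completes a solution for $Q$.

Each vertex has a \emph{toll}, initially $0$, that bounds the cost of joining it to the kernel of its hub. Some vertices are temporarily marked \emph{dirty}.

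\medskip\textbf{Blocks:} At the start of stage $j$, add weightless connectors inside hubs, so that they form a tree together with the spent and fresh edges. We need one connector per cut edge, and at most two at any vertex. Their ends are dirty during this stage.

Suppose that $w(T)\ge b_j$. The edges with weight at least $L^2z_j$ on both sides form a non-empty subtree, the \emph{trunk}. A trunk vertex is \emph{heavy} if the non-trunk branches at it weigh at least $Lz_j$. These branches then form a \emph{leaf block}, with that vertex as its \emph{boundary}. Every leaf of the trunk has a leaf block of weight at least $L^2z_j$.

Assign the branches at each other trunk vertex to an incident trunk edge. Split the trunk into paths at its heavy vertices and its branching vertices. Cut each path greedily into \emph{segments} of weight between $z_j$ and $3Lz_j$, counting assigned branches. The last segment of a path may weigh less than $z_j$, and is then \emph{short}. The boundary of a segment consists of the two ends of its trunk path.

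Leaf blocks and segments are the \emph{blocks}. They weigh at most $b_j$. A vertex of a block is \emph{interior} if it is not in the hub of a boundary vertex. A block is \emph{clean} if it has no dirty vertex. A clean block is a subtree of $T$, and edges of $T$ leave it only at its boundary.

If $w(T)<b_j$, this is the \emph{last stage}. Then all of $T$ is one leaf block, with an arbitrary boundary vertex.

\begin{definition}[Replacement]
Let $B$ be a clean block. A \emph{root hyperedge} consists of at most $k-1$ vertices of $B$ and one \emph{target}. The target is any vertex that is interior neither to $B$ nor to a block already peeled in this stage. A \emph{replacement} for $B$ consists of edges of $B$, hyperedges of at most $k$ vertices of $B$, and root hyperedges. Each of its components on $V(B)$ must be null, contain a boundary vertex, or meet a root hyperedge.

The \emph{price} of an edge is its weight. The price of a hyperedge is its cost plus the tolls of its vertices, plus $\rho_j$ for a root hyperedge.
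\end{definition}

Suppose the non-root hyperedges of a replacement are given \emph{ranks}, and \emph{nominal prices} no smaller than their prices. We call the replacement \emph{$\sigma$-local} if the following holds for each such hyperedge $e$: the subtrees $T[e']$ of no larger rank that meet $T[e]$ have a union of weight at most $\sigma$ times the nominal price of $e$. For edges and root hyperedges, the nominal price is the price.

\begin{lemma}[Dynamic Program]\label{lem:dp}
For constant $\sigma$, we can find in polynomial time a replacement whose price is at most $1+\nu$ times the nominal price of any $\sigma$-local replacement.
\end{lemma}

The proof is in the Appendix. We use $\sigma=O(L^2\Delta)$, and call $B$ \emph{good} if the replacement found has price at most $(1-\nu)w(B)$.

\subsection{The Peeling Algorithm}

A \emph{link} in stage $j$ is a pair of vertices at distance at most $\lambda_j$, neither of which is interior to a block peeled in this stage. Suppose the boundary vertices of a clean segment lie in different hubs. Removing its fresh edges and interior hubs splits the tree of hubs into two sides, and the segment is \emph{bypassed} if a link joins them. All other clean blocks count as bypassed.

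\textbf{Step 1.} While some clean, bypassed, good block that is not short has not been drawn, \emph{draw} it: with probability $q$, peel it. To \emph{peel} $B$, do the following.
\begin{itemize}[nosep]
\item Buy its replacement, joining each vertex of a hyperedge to its kernel.
\item Consider the components of the replacement together with the spent edges of $B$. One that has no boundary vertex and meets no root hyperedge is a null union of interior hubs. Their kernels form a finished set. The other interior kernels become pending.
\item If the boundary vertices lie in different hubs, declare one fresh edge between them cut. Buy a bypassing link with its tolls, and merge the hubs of its ends.
\item Make all other edges of $B$ spent, without buying them. Raise the tolls of the interior vertices by $w(B)$.
\item Mark as dirty, until the end of the next stage, the boundary of $B$, the ends of the link and of the cut edge, and the vertices of the root hyperedges.
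\end{itemize}

\textbf{Step 2.} In the last stage, buy all fresh edges. Otherwise, call a clean segment a \emph{barrier} if it is neither short nor bypassed. Removing the fresh edges and interior hubs of the barriers splits the tree of hubs into \emph{cells}. A \emph{region} consists of a cell and all vertices and edges of its adjacent barriers. It is \emph{large} if it weighs at least $L^2z_j$. Buy the fresh edges of every region that is large or has a dirty vertex.

\begin{lemma}[Regions]\label{lem:regions}
\begin{enumerate}[label=(\alph*),nosep]
\item A set of pairwise linked vertices lies in one region.
\item Each vertex lies in $O(1)$ regions. A region that is not bought is a subtree of $T$ and meets $O(L^2)$ regions.
\item The barriers and short segments in large regions weigh at most $O(\nu)$ times the weight bought or peeled in the stage, plus $O(b_j)$ per dirty vertex.
\end{enumerate}
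\end{lemma}

\begin{proof}
Cells and barriers alternate in a tree, and no link passes over a barrier. This gives (a). For (b), a vertex lies in at most five blocks. A region that is not bought contains no connector or bought link, and it has at most $L^2$ barriers.

For (c), view the cells as the nodes of a tree whose edges are the barriers. The degrees of the large cells sum to at most twice their number plus the number of leaves. The region of a leaf without dirty vertices contains one whole side of a trunk edge, unaffected by Step~1, so it is large. Thus there are $O(1)$ barriers, each of weight at most $3Lz_j$, per large region and per dirty vertex.

A short segment ends at a heavy vertex or at a branching vertex of the trunk. In the first case, charge it to the leaf block there, which lies in the same cell. There are fewer branching vertices than trunk leaves, and the leaf blocks of all trunk leaves are bought or peeled.
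\end{proof}

We check that the state is maintained. Consider a peel in stage $j$. The ends of its cut edge are dirty, and so they are linked in stage $j+1$. The same holds for the vertices of each root hyperedge, since $b_j\le\lambda_{j+1}$. By Lemma~\ref{lem:regions}(a), after stage $j+1$ the block and all its targets lie in one hub. At that point its cut edge is spent, and we add its pending sets to the kernel.

It follows that a hub without dirty vertices consists of its kernel and of whole finished sets, and that no pending set depends on it. So new finished sets are indeed null.

A vertex that is not interior to a block peeled in stage $j$ or later has toll at most $\sum_{i<j}b_i\le\rho_j$. Hence a link costs at most $3\lambda_j\le3\nu^2w(B)$, and peeling $B$ saves at least $\nu w(B)/2$. A peel uses at most $b_j/\rho_j\le\Delta$ root hyperedges, so it creates $O(k\Delta)$ dirty vertices.

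\subsection{Comparing with a Solution}

Let $\cO$ be a solution for $Q$ made of hyperedges of $2$ to $k$ terminals, chosen independently of the algorithm's randomness. Let $P$ be the expected total weight of the peeled blocks, and put
\[
\err=\nu\big(c(T)+\cost(\cO)\big)+P/q .
\]

The \emph{rank} of $e\in\cO$ is the first stage $j$ with $\cost(e)\le\lambda_j$ in which no vertex of $e$ is interior to a peeled block. If the last stage comes first, it is the rank. We call $e$ \emph{delayed} if it has rank $j$ and $\cost(e)\le\lambda_{j-1}$. A block of a stage $j$ other than the last is \emph{spoiled} if an interior vertex lies in a hyperedge of larger rank, or in a delayed one of rank $j$.

\begin{definition}[Inspected and Far]
A block is \emph{inspected} if it lies in a large region or in the last stage, is clean and bypassed after Step~1, and is not short, drawn, or spoiled. An edge is inspected if it is bought as a fresh edge of an inspected block.

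A hyperedge of rank $j$, where $j$ is not the last stage, is \emph{far} if some but not all of its vertices are interior to some inspected block of stage $j$.
\end{definition}

For each $e\in\cO$ fix a cheapest Steiner tree $H_e$, and order $e$ cyclically along an Euler tour of $H_e$. A \emph{run} of a far hyperedge of rank $j$ is a maximal interval of vertices interior to the same inspected block of stage $j$. Each remaining vertex is a run by itself. Let $H'_e$ be the subtree of $H_e$ spanned by the first vertices of the runs.

\begin{lemma}[Peeling]\label{lem:peel}
The algorithm returns a solution for $Q$ of expected cost at most $c(T)-\nu P/2$. Moreover:
\begin{enumerate}[label=(P\arabic*),nosep]
\item The edges that are not inspected have expected length $O(\err)$. Also $\E\sum_{e\in\cO}k\rho_{\operatorname{rank}(e)}=O(\err)$.
\item For an inspected block $B$, every replacement made of edges and root hyperedges has price at least $(1-2\nu)w(B)$.
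\item $c(T)\le\cost(\cO)+\E\sum_{e\text{ far}}c(H'_e)+O(\err)$. The same holds with the last vertices of the runs in place of the first.
\item Take any moats such that each pair $u,v$ is separated by mass at most $d(u,v)$. Those that separate a far hyperedge of some rank $j$, but are crossed by no edge spent by the end of stage $j$, have expected mass $O(\err)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound on the cost was shown above.

(P1) A hyperedge is delayed by at least $i$ stages with probability at most $(kq)^i$. Together with \eqref{eq:shift}, this shows that
\[
\E\Big[k\,b_{\operatorname{rank}(e)-1}+k\,b_{\operatorname{rank}(e)}\mathbf 1_{[e\text{ delayed}]}\Big]=O(\nu)\cost(e).
\]
This proves the second claim. Since the $b_j$ grow geometrically, it also bounds the weight of the spoiled blocks. The drawn blocks have expected weight $P/q$. A dirty vertex in stage $j$ accounts for weight $O(b_j)$ in blocks that are not clean and in bought regions that are not large. For a peeled block $B$, this adds up to $O(kL^2\Delta^2)w(B)=O(w(B)/q)$. Lemma~\ref{lem:regions}(c) covers the rest.

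(P2) An inspected block is not good. By Lemma~\ref{lem:dp}, every $\sigma$-local replacement for it has nominal price at least $(1-2\nu)w(B)$.

(P3) We build such a replacement for each inspected block. As the stages proceed, we discard a hyperedge once it lies in one hub. In each stage $j$ other than the last, we also \emph{retire} a surviving hyperedge $e$ of rank less than $j$ in two cases:
\begin{itemize}[nosep]
\item $e$ has a vertex interior to a peeled block;
\item $e$ has a vertex interior to an inspected block, and $T[e]$ contains a boundary vertex of that block.
\end{itemize}
A retired hyperedge is replaced by the edges of $T[e]$.

The vertices of a survivor of rank $i$ are pairwise linked in each completed stage from $i$ on. So they have toll at most $\rho_i$, and in each of these stages $T[e]$ lay in a region that was not bought. This has two consequences.

First, in stage $j$, the subtrees of rank less than $j$ through a given vertex have a union of weight $O(L^2z_{j-1})=O(\lambda_j)$. Retiring therefore adds fresh edges of weight $O(\lambda_j)$ per peeled or inspected block, and $O(\nu)c(T)$ in total.

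Second, give a survivor $e$ of rank $i$ the nominal price $\cost(e)+k\rho_i$. By Lemma~\ref{lem:regions}(b), after stage $i$ the surviving subtrees of rank at most $i$ that meet $T[e]$ have a union of weight $O(L^4z_i)\le\sigma\rho_i$. During stage $i$, an entire block weighs at most $b_i\le\sigma\rho_i$.

For an inspected block $B$ of stage $j$, take:
\begin{itemize}[nosep]
\item its spent edges, and its edges that come from retired hyperedges;
\item the survivors that have a vertex interior to $B$ and are not far (these lie in $V(B)$);
\item for each run interior to $B$ of a far hyperedge of rank $j$, the root hyperedge formed by the run and the first vertex of the next run.
\end{itemize}
Since $B$ is not spoiled, a component that has no boundary vertex and meets no root hyperedge separates no member of $\cO$. So it is null, and we have a $\sigma$-local replacement.

By Lemma~\ref{lem:regions}(a), every hyperedge used here lies in one hub after the stage, and is not used again. Twice the length of a subtree is the length of its tour. Hence the root hyperedges of a far $e$ cost at most $c(H_e)+c(H'_e)$ together. Summing over the inspected blocks and using (P1) proves (P3). Reversing the tours gives the version with last vertices.

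(P4) After stage $j$, each far hyperedge of rank $j$ lies in one hub. Choose a maximal set of pairs inside these hyperedges that forms a forest on the components of the spent edges. It has at most one pair per cut edge, hence at most one per block peeled in stage $j$. Every moat in question separates one of these pairs, and each pair is at distance at most $\lambda_j$.
\end{proof}

\section{Obtaining Large Gain or Twins}\label{sec:twins}

Let $T$ be as in Theorem~\ref{thm:tree}. Counting degrees in the tree of parts gives
\[
c(T)=\int\Big(2|\cA^t|-2+\sum_{D\text{ dead at }t}(2-\deg_T(D))\Big)dt\ \le\ (2+\delta)y ,
\]
where we integrate until the last death. We may assume that $c(T)\ge(2-\delta)y$, since otherwise we return $T$. Then
\begin{equation}\label{eq:deficit}
\int\sum_{D\text{ dead at }t}(\deg_T(D)-2)^+\,dt\ \le\ 2\delta y .
\end{equation}

\begin{definition}[Twins]\label{def:twins}
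An \emph{$\eta$-pairing} is a family of \emph{twins} $(a,b,r)$, where $a,b$ are terminals and $d(a,b)\le(2+\eta)r$, with the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item $(1-\eta)y\le\sum2r\le y$. The pairs $ab$, together with edges of cost at most $\eta y$, form a solution for $Q$.
\item At each time $t\in[\eta r,r]$, the vertices $a$ and $b$ lie in two active parts whose union is null. We call these \emph{twin parts}. At any one time, all twin parts are distinct.
\item For $t\in[\eta r,r]$, the parts of $a$ and of $b$ at time $r$ each contain only one member of $\cA^t$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:twins}
For every $\eta>0$ there is a $\gamma>0$ such that the following holds when $\delta\le\gamma$. Either a polynomial-time algorithm finds a solution for $Q$ of expected cost at most $(2-2\gamma)y$, or an $\eta$-pairing exists.
\end{lemma}

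We prove this in the rest of the section. Run the peeling algorithm with $\nu$ a sufficiently small multiple of $\eta^2$, and let $\gamma=\nu^2q/6$. If $P\ge\nu qy$, we are done. Otherwise choose $\cO$ with $\cost(\cO)\le(1+3\nu)y$, so that $\err=O(\nu)y$. We call a quantity \emph{negligible} if its expectation is $O(\nu)y$.

\subsection{Most Moats Surround a Single Run}

An edge is \emph{lost} if it is not inspected, or if it is bought in a stage $j$ and its time exceeds $\lambda_j$.

\begin{lemma}\label{lem:lost}
The lost edges have negligible length.
\end{lemma}

\begin{proof}
Let $B$ be inspected in stage $j$. Suppose that no member of $\cA^{\lambda_j}$ lies in $B$ and avoids its boundary. Then the edges of $B$ of time at most $\lambda_j$ form a replacement. By (P2), the other edges weigh at most $2\nu w(B)$. The remaining blocks weigh at most $\sum_jb_j|\cA^{\lambda_j}|$, which is negligible by \eqref{eq:shift}. Now apply (P1).
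\end{proof}

A non-null moat is \emph{simple} for $e$ if one edge of $H_e$ crosses it, and no other edge of any of the trees $H_{e'}$ does. A moat $(S,t)$ that is simple for a far $e$ of rank $j$ is \emph{full} if $\lambda_{j-1}<t\le\lambda_j$, all of $S\cap Q$ is interior to one inspected block of stage $j$, and $S$ contains a whole run of $e$.

\begin{lemma}\label{lem:full}
The moats that are not full have negligible mass.
\end{lemma}

\begin{proof}
Every non-null moat is crossed, so the moats that are not simple have mass $O(\nu)y$. By (P3),
\[
\sum_{e\text{ not far}}\cost(e)+\sum_{e\text{ far}}\big(c(H_e)-c(H'_e)\big)
\]
is negligible, for first and for last vertices. So consider a moat $(S,t)$ that is simple for a far $e$ of rank $j$. Those with $t\le\lambda_{j-1}$ have mass at most $k\lambda_{j-1}$ for each $e$, which is negligible in total by (P1).

By (P4) and Lemma~\ref{lem:lost}, we may assume that $S$ is crossed by an edge spent by the end of stage $j$, and by no lost edge. That edge has time greater than $t>\lambda_{j-1}$. So it is bought in an inspected block $B$ of stage $j$, and $t\le\lambda_j$.

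The moats up to time $\lambda_j$ that contain a boundary vertex of $B$ have mass at most $2\lambda_j\le2\nu^2w(B)$. Ignore these too. Then $S\cap Q\subseteq V(B)$. If $S$ met the hub of a boundary vertex, an edge spent in an earlier stage would cross it, and that edge would be lost. So $S\cap Q$ is interior to $B$.

Now $S\cap e$ is an interval within one run. If it misses the first vertex of the run, the edge crossing $S$ is not in $H'_e$. The same holds for the last vertex. Both cases have negligible mass.
\end{proof}

We name a run by its first vertex $a$, and write $a^+$ for the next run. The full moats that are simple for its hyperedge and contain it form a chain. Let $r_a$ be their mass, $A_a\subseteq Q$ the largest of their sets, and $t_a$ the supremum of their times. Let $m_a$ be the mass of all moats inside $A_a$ with times in $(\lambda_{j-1},t_a]$. Then $r_a\le t_a-\lambda_{j-1}\le m_a$. For an empty chain put $r_a=m_a=0$.

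The sets $A_a$ of one rank are disjoint. Indeed, such a set separates every far hyperedge of that rank that it meets, and it is crossed only once. So $\sum m_a\le y$. By Lemma~\ref{lem:full}, the sums
\begin{equation}\label{eq:small}
\sum_a(m_a-r_a)\qquad\text{and}\qquad\sum_{e\in\cO}\Big(\cost(e)-\sum_{\text{runs }a\text{ of }e}r_a\Big)
\end{equation}
are negligible, and all their terms are non-negative.

\begin{lemma}[Equal Radii]\label{lem:equal}
The sum $\sum_a|r_a-r_{a^+}|$ is negligible.
\end{lemma}

\begin{proof}
Let $\ell_a\ge r_a+r_{a^+}$ be the distance from $a$ to $a^+$ in $H_e$. Since $\sum\ell_a\le2\cost(\cO)$, the sum $\sum(\ell_a-r_a-r_{a^+})$ is negligible. Let $R$ be the set of runs with $r_a>r_{a^+}$.

Fix an inspected block $B$ of a stage $j$ other than the last, and let $R_B$ be the runs of rank $j$ in $R$ that are interior to it. We build a replacement using the root hyperedges $\{a,a^+\}$ for $a\in R_B$. Identify $R_B$ and the boundary of $B$ into a root, and keep its part active. Coarsen the hierarchy on $B$ and prune it. All components except that of the root are null, so the remaining edges complete the replacement.

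Let $\lambda_{j-1}<t\le\lambda_j$. Suppose that $n$ active parts meet $B$, and that $n'$ of them are full moats of runs in $R_B$. By Lemma~\ref{lem:prune}, the remaining edges cross active parts at most $2(n-n')$ times. All edges of $B$ together cross them at least $2n-2-\sum_{D\text{ dead}}(\deg_B(D)-2)^+$ times.

Integrate over $t$ and sum over all blocks. By \eqref{eq:deficit}, the removed edges cross mass at least $2\sum_Rr_a$ at these times, up to a negligible amount. A removed edge that contributes and is not fresh is lost. So the removed edges also have weight at least $2\sum_Rr_a$, up to a negligible amount.

The root hyperedge of $a$ has price at most $\ell_a+3\rho_j$. By (P1) and (P2), $\E\sum_R(2r_a-\ell_a)\le O(\nu)y$. Hence $\sum_R(r_a-r_{a^+})$ is negligible. Around each cycle of runs, this is half the sum in the lemma.
\end{proof}

Fix an outcome in which all these sums, as well as $\sum_{e\text{ far}}\lambda_{\operatorname{rank}(e)-1}$, are $O(\nu)y$.

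\subsection{Three or More Runs Give Gain}

For a family $\cS$ of hyperedges, let $\cA^t/\cS$ arise from $\cA^t$ by merging parts that meet a common hyperedge. Following~\cite{GT25}, put
\[
\gain(\cS)=2\int\big(|\cA^t|-|\cA^t/\cS|\big)\,dt .
\]
The integrand is a rank in a graphic matroid, so $\gain$ is monotone and submodular. Buy $\cS$, identify the vertices of each hyperedge, coarsen, and prune. By Lemma~\ref{lem:prune}, this is a solution of cost at most $2y-\gain(\cS)+\cost(\cS)$.

Build $\cS$ greedily, adding a hyperedge of $2$ to $k$ terminals as long as its marginal gain is at least $\frac76$ of its cost. Then $\gain(\cS)-\cost(\cS)\ge\gain(\cS)/7$. By submodularity, $\gain(\cS)\ge\gain(\cS^*)-\frac76\cost(\cS^*)$ for every family $\cS^*$ of such hyperedges.

Let $\cS^*$ be the far hyperedges with at least three runs, and let $r^*$ be the sum of $r_a$ over their runs. At each time, $e$ merges its own full moats, so
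\[
\gain(\cS^*)\ \ge\ 2\sum_{e\in\cS^*}\Big(\sum_ar_a-\max_am_a\Big).
\]
With three or more runs, $3\max r_a\le\sum r_a+\sum|r_a-r_{a^+}|$. So \eqref{eq:small} and Lemma~\ref{lem:equal} give $\gain(\cS^*)\ge\frac43r^*-O(\nu)y$ and $\cost(\cS^*)\le r^*+O(\nu)y$. The greedy solution costs at most $2y-r^*/42+O(\nu)y$. We are done unless $r^*=O(\nu)y$.

\subsection{Two Runs Give Twins}

For a far $e$ of rank $j$ with exactly two runs $a,b$, put $r=\min\{r_a,r_b\}$ and
\[
x_e=(\cost(e)-r_a-r_b)+|r_a-r_b|+(m_a-r_a)+(m_b-r_b)+\lambda_{j-1}.
\]
Then $\sum x_e=O(\nu)y$. We make $(a,b,r)$ a twin if $x_e\le\sqrt\nu\,r$.

All other hyperedges together cost $O(\sqrt\nu)y$. For a twin, $d(a,b)\le2r+x_e$. The subtree of $H_e$ spanned by either run avoids the edges crossing full moats, so it costs at most $x_e$. This proves (i) of Definition~\ref{def:twins}.

Let $3\sqrt\nu\,r\le t\le r$, so that $\lambda_{j-1}<t<t_a$. The set $A_a$ contains a member of $\cA^t$. If such a member avoided $a$, it would contain moats avoiding $a$ at all earlier times. This would give $m_a-r_a\ge t-\lambda_{j-1}>x_e$, which is impossible. So the part of $a$ is the only active part in $A_a$, and the rest of $A_a$ is null. The same holds for $b$.

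No hyperedge of $\cO$ is separated by $A_a\cup A_b$, so this set is null. Finally, twin parts at the same time come from the same rank, so they are distinct. This proves (ii) and (iii), and hence Lemma~\ref{lem:twins}.

\section{Matching the Twins}\label{sec:matching}

We now use peeling a second time, with coarser parameters. In this section $\nu$ is a small absolute constant, and $L,k,\Delta,q$ are derived from it as before. Put $\Gamma=\Delta^{L^6}$.

\begin{lemma}\label{lem:matching}
Let $\eta$ be sufficiently small in terms of $\nu$, and let $\delta\le\eta$. If an $\eta$-pairing exists, then with constant probability we can find a solution for $Q$ of cost at most $(2-\eta)y$.
\end{lemma}

Lemmas~\ref{lem:twins} and~\ref{lem:matching} imply Theorem~\ref{thm:tree}. Take $\delta=\min\{\eta,\gamma\}$, run all the algorithms repeatedly, and return the best solution.

\subsection{A Forest Containing a Matching}

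Let $\Lambda_i=\Gamma^{i-1+U'}$, with $U'$ uniform in $[0,1]$. Fix $i\ge1$ and put $s=\Lambda_{i-1}$. For $A\in\cA^s$, let $\tau_A\le\Lambda_i$ be the largest time such that, during $[s,\tau_A)$, the part containing $A$ is active and contains no other member of $\cA^s$. Let $g(u)$ be the total time before $s$ that $u$ spends in active parts.

Two members $A,B\in\cA^s$ are \emph{compatible} if $A\cup B$ is null and some $u\in A$, $v\in B$ in $Q$ satisfy
\begin{equation}\label{eq:compatible}
d(u,v)\ \le\ g(u)+g(v)+2(\tau-s)+3\eta\Lambda_i,\qquad\text{where }\tau=\min\{\tau_A,\tau_B\}.
\end{equation}
Compute a maximum matching $M_i$ of compatible pairs. Represent each pair by an edge $uv$ of length $d(u,v)$, with time $s$ and \emph{end time} $\tau$. Since $|\cA^t|$ is non-increasing, $\sum_i|M_i|\Lambda_i\le\Gamma y$.

Let $u_i$ be the number of unmatched members of $\cA^s$. Let $n(t)$ be the number of active parts at time $t$ that are not twin parts, so $\int n(t)\,dt\le2\eta y$. The two parts at time $s$ of a twin with $\eta r\le s\le r\le\Lambda_i$ are compatible, because $\tau\ge r$ and $g(a),g(b)\ge s-\eta r$. Hence $u_i\le n(s)+|\cA^{\Lambda_i}|$.

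By \eqref{eq:shift} and Markov's inequality, with probability at least $1/2$ we have
\begin{equation}\label{eq:goodshift}
\sum_i\Lambda_iu_i=O(y/\ln\Gamma)\qquad\text{and}\qquad\sum_i\int_{\Lambda_i/\Delta}^{\Lambda_i}|\cA^t|\,dt=O(\nu)y .
\end{equation}
Fix such a $U'$.

Coarsen the hierarchy by all matching edges, and prune it to get a forest $F$. Its components are null. Each matching edge lowers the total mass by at least $\tau-s$. By \eqref{eq:compatible}, it costs at most the mass of the new moats it crosses plus $2(\tau-s)+3\eta\Lambda_i$. So Lemma~\ref{lem:prune} gives
\begin{equation}\label{eq:F}
c(F)\ \le\ 2y+3\eta\Gamma y-2\sum_{D\text{ detached}}t_D .
\end{equation}
We may assume that $c(F)\ge(2-\eta)y$, since otherwise we return $F$.

\subsection{Splitting into Independent Trees}

Put $\beta=\sqrt{\eta\Gamma}$, which we may assume is much smaller than $\nu^2q$.

\begin{lemma}\label{lem:cluster}
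We can add edges $Z$ of cost $O(\beta)y$ to $F$, so that $F\cup Z$ is a forest whose components $C$ satisfy $\sum_C\OPT(C)\le(1+O(\beta))y$.
\end{lemma}

\begin{proof}
Let $O$ be the solution in Definition~\ref{def:twins}(i). We first show that some set $J$ of pairs in $Q$, of total length $O(\beta^2)y$, has the following property: terminals connected in $O$ are also connected in $F\cup J$.

For the analysis, prune again, with both vertices of every twin as anchors of time $\eta r$. This gives $F^+\supseteq F$, which satisfies \eqref{eq:F} up to an additional $\eta y$. Since $c(F)\ge(2-\eta)y$, both $c(F^+\setminus F)$ and the sum of $t_D$ over the detached sets of $F^+$ are $O(\beta^2)y$.

A non-exempt dead set that contains a vertex of a twin $(a,b,r)$ dies at time $r$ or later. Choose a maximal set of twin pairs that forms a forest on the components of $F^+$, and root this forest. Charge each chosen pair to the component below it. The pair has length at most $3t_D$, where $D$ is the detached set of that component. Let $J$ consist of these pairs, the edges of $F^+\setminus F$, and the non-twin edges of $O$, doubled and shortcut to terminals.

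Now we use the clustering of~\cite{BHM11}; we include the short argument. Contract each tree of $F$ to a node, and give it a budget of $\beta$ times its cost. Grow moats on these nodes, using the distances between the trees as edge costs. A part is active while one of its nodes has budget left, and it spends such a budget. Let $Z$ be the pruned forest. By \eqref{eq:forest}, $c(Z)\le2\beta c(F)$.

Call a node \emph{exceptional} if $J$ crosses every moat it pays for. The exceptional trees cost at most $c(J)/\beta=O(\beta)y$. Let $u,v$ be non-exceptional nodes connected by $J$. Then $u$ pays for a moat containing $v$, so no dead set contains $u$ without $v$. The same holds with $u$ and $v$ exchanged. So $u$ and $v$ are connected in $Z$.

Add the exceptional trees to $O$. In each resulting component, the terminals outside exceptional trees form a null set, which lies in a single component $C$ of $F\cup Z$. Assign the component to that $C$. The components assigned to $C$, together with the exceptional trees in $C$, form a solution for $C$.
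\end{proof}

\subsection{Peeling the New Trees}

Subdivide the new edges into pieces of length at most $1$. A piece inherits the time and end time of its edge. We extend the moats of the \emph{original} hierarchy along each new edge, in order of time from both ends. Then each piece crosses at most its length in mass, and moats of the same time stay disjoint. From now on we use only these moats.

Run the peeling algorithm on each tree of $F\cup Z$, with a common $U$. Let $\cO$ be the union of hyperedge solutions for these trees, with $\cost(\cO)\le(1+O(\nu))y$. Let $P$ be the total expected peeled weight.

We claim that $P\ge\nu qy$. The expected cost is then at most $(2+O(\beta)-\nu^2q/2)y$, and Lemma~\ref{lem:matching} follows by Markov's inequality. So suppose that $P<\nu qy$, and again call a quantity negligible if its expectation is $O(\nu)y$.

Define $i(j)$ by $\Lambda_{i(j)-1}<\lambda_j\le\Lambda_{i(j)}$. An edge is \emph{optional in stage $j$} if it is in $Z$, has time greater than $\Lambda_{i(j)-1}$, or is a matching edge with end time greater than $\lambda_j$. It is then optional in all earlier stages too. Call a piece \emph{lost} if it is not inspected, or is optional in the stage in which it is bought.

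\begin{lemma}\label{lem:lost2}
The lost pieces have negligible length.
\end{lemma}

\begin{proof}
At time $\Lambda_{i(j)-1}$, a part of the coarsened hierarchy is null unless it contains an unmatched active part. By Lemma~\ref{lem:prune}(a), the edges of $F$ up to that time form at most $u_{i(j)}$ non-null components. At most $|\cA^{\lambda_j}|$ of these edges are optional. So deleting all optional edges leaves at most $u_{i(j)}+2|\cA^{\lambda_j}|$ non-null components.

Each of these components lies in at most one block while avoiding its boundary. Such blocks weigh at most $\sum_jb_j(u_{i(j)}+2|\cA^{\lambda_j}|)$, which is negligible by \eqref{eq:goodshift} and \eqref{eq:shift}. In any other inspected block, the edges that are not optional form a replacement. Now apply (P2) and (P1).
\end{proof}

\begin{lemma}\label{lem:farmass}
The moats that separate a far hyperedge have negligible mass.
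\end{lemma}

\begin{proof}
Call a moat $(S,t)$ \emph{paid} if it is crossed by a lost piece, or by a matching edge with end time at most $t$. By \eqref{eq:compatible}, an edge of $M_i$ crosses mass at most $3\eta\Lambda_i$ after its end time. So the paid moats have negligible mass.

Let $(S,t)$ be unpaid and separate a far hyperedge of rank $j$. By (P1) we may assume that $t>\lambda_{j-1}$. By \eqref{eq:goodshift} we may then assume that $t>\Lambda_{i(j)-1}$. By (P4) we may assume that $S$ is crossed by a piece spent in a stage $j'\le j$.

This piece lies in an inspected block $B$ and is not optional in stage $j'$. An edge of $T$ crossing $S$ has time greater than $t$ and would be optional. So the piece belongs to an edge of $M_{i(j')}$, whose end time satisfies $t<\tau\le\lambda_{j'}$.

Let $S'$ be the moat at time $t$ at the other end of this matching edge. Let $\Sigma$ consist of $S$, $S'$, and the vertices on the edge. At time $t$, these sets are disjoint for different matching edges, by the definition of $\tau$. So the moats for which $\Sigma$ contains a boundary vertex of $B$ have mass at most $4\lambda_{j'}\le4\nu^2w(B)$, which is negligible in total.

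In the remaining case, some piece of $B$ leaves $\Sigma$. It crosses $S$ or $S'$, and it is spent by the end of stage $j'$. It does not belong to $M_{i(j')}$, again by the definition of $\tau$. If it belongs to an earlier matching, its end time is at most $t$. Otherwise it is optional in stage $j'$, and hence lost. So $S'$ is paid. Each paid moat plays the role of $S'$ at most once.
\end{proof}

Every non-null moat separates some hyperedge of $\cO$. By Lemma~\ref{lem:farmass}, the hyperedges that are not far have expected cost at least $(1-O(\nu))y$. So the far ones have negligible cost. Then (P3) gives $c(F)\le(1+O(\nu))y$. For a small enough absolute constant $\nu$, this contradicts $c(F)\ge(2-\eta)y$. This proves Lemma~\ref{lem:matching} and Theorem~\ref{thm:tree}.

\section{The Approximation Ratio}\label{sec:ratio}

We return to the tested moat-growing algorithm and the notation of Section~\ref{sec:tested}. When it ends, we partition $V$ into null \emph{territories}, recursively from the final parts. For a dead set $W$:
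\begin{itemize}[nosep]
\item if $W$ is insured or improvable, its territory is $V(T_W)$, and we recurse on its children;
\item otherwise its territory is its core, and we recurse on its maximal detached proper subsets.
\end{itemize}
All sets visited are detached in $\hF$, and inside each of them $\hF$ has not changed since its death. Each territory is a union of components of $\hF$. Its \emph{mass} is the mass they own, which is $y_W$ in the first case. The masses sum to $y$.

The algorithm returns the cheaper of two solutions.
\begin{itemize}
\item $F_1$ is the tight forest, pruned with no anchors.
\item For $F_2$, select each improvable territory independently with probability $p=\mu\delta/4$. In a selected territory, replace the edges of $\hF$ by the solution found in its test.
\end{itemize}

Both are feasible. Let $\Theta$ be the sum of the death times of the visited sets, and let $y_{\rm imp}$ be the mass of the improvable territories. Since $F_1\subseteq\hF$, inequality \eqref{eq:forest} gives $c(F_1)\le2y-2\Theta$.

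The solution for an improvable $W$ uses at most $2y_W/\mu$ discounted edges. These lie in other territories. Such an edge has to be bought again only if its own territory is selected too. Hence
\[
\E\,c(F_2)\ \le\ 2y+3\zeta y-p\delta\,y_{\rm imp}+\frac{2p^2}{\mu}\,y_{\rm imp}\ =\ 2y+3\zeta y-\frac{\mu\delta^2}{8}\,y_{\rm imp}.
\]
Recall that $c(\OPT)\ge(1-4\xi)y+X$ and $X\ge0$. There are four cases.

\begin{enumerate}
\item If $X>10\xi y$, then $c(\OPT)\ge(1+6\xi)y$, while $c(F_1)\le2y$.
\item If $\Theta\ge\theta y/10$, then $c(F_1)\le(2-\theta/5)y$. This suffices because $\xi\ll\theta$.
\item If $y_{\rm imp}\ge y/10$, then $\E\,c(F_2)\le(2-\mu\delta^2/100)y$. This suffices because $\xi\ll\mu\delta^2$.
\item Otherwise, the insured territories have mass at most $2\Theta/\theta\le y/5$. So the exhausted ones have mass at least $0.7y$. The core of an exhausted set $W$ crosses every moat it owns, except for mass at most $t_W$. All its edges have spent their budget. So the total spending $s$ is at least $\xi(0.7y-\Theta)\ge0.6\,\xi y$.

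The optimum does not leave a null set by exactly one edge, since that edge could be deleted. By Lemma~\ref{lem:waste}, it therefore crosses null moats of mass at least $s-\eps y$ twice or more. Thus
\[
c(\OPT)\ \ge\ (y-\eps y-s)+2(s-\eps y)\ \ge\ (1+\xi/2)\,y ,
\]
while $c(F_1)\le2y$.
\end{enumerate}

In each case, the expected cost is at most $(2-\xi/2)\,c(\OPT)$. Repeating the random selection, and making the initial rounding loss small enough, proves Theorem~\ref{thm:main} with $\delta_0=\xi/8$.

{\small
\begin{thebibliography}{GGK$^+$18}
\bibitem[AGH$^+$25]{AGHJM25} A.~Ahmadi, I.~Gholami, M.~Hajiaghayi, P.~Jabbarzade, and M.~Mahdavi. Breaking a long-standing barrier: $2-\varepsilon$ approximation for Steiner forest. In \emph{FOCS}, 2025. arXiv:2504.11398.
\bibitem[AKR95]{AKR95} A.~Agrawal, P.~Klein, and R.~Ravi. When trees collide: an approximation algorithm for the generalized Steiner problem on networks. \emph{SIAM J. Comput.}, 24(3):440--456, 1995.
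\bibitem[BD97]{BD97} A.~Borchers and D.-Z.~Du. The $k$-Steiner ratio in graphs. \emph{SIAM J. Comput.}, 26(3):857--869, 1997.
\bibitem[BHM11]{BHM11} M.~Bateni, M.~Hajiaghayi, and D.~Marx. Approximation schemes for Steiner forest on planar graphs and graphs of bounded treewidth. \emph{J. ACM}, 58(5), 2011.
\bibitem[CDW15]{CDW15} B.~Cou\"etoux, J.~M.~Davis, and D.~P.~Williamson. A $3/2$-approximation algorithm for some minimum-cost graph problems. \emph{Math. Program.}, 150, 2015.
\bibitem[CML25]{CML25} C.~Coupette, A.~Montaseri, and C.~Lenzen. Model-agnostic approximation of constrained forest problems. In \emph{DISC}, 2025.
\bibitem[DS20]{DS20} Z.~Dvo\v{r}\'ak and J.-S.~Sereni. On fractional fragility rates of graph classes. \emph{Electron. J. Combin.}, 27(4), 2020. arXiv:1907.12634.
\bibitem[DW71]{DW71} S.~E.~Dreyfus and R.~A.~Wagner. The Steiner problem in graphs. \emph{Networks}, 1(3):195--207, 1971.
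\bibitem[GGK$^+$18]{GGKMSSV18} M.~Gro{\ss}, A.~Gupta, A.~Kumar, J.~Matuschke, D.~R.~Schmidt, M.~Schmidt, and J.~Verschae. A local-search algorithm for Steiner forest. In \emph{ITCS}, 2018.
\bibitem[GT25]{GT25} A.~Gupta and V.~Traub. Steiner forest: A simplified better-than-2 approximation. arXiv, November 2025; also in \emph{STOC}, 2026.
\bibitem[GW95]{GW95} M.~X.~Goemans and D.~P.~Williamson. A general approximation technique for constrained forest problems. \emph{SIAM J. Comput.}, 24(2):296--317, 1995.
\bibitem[HKKN11]{HKKN11} M.~Hajiaghayi, R.~Khandekar, G.~Kortsarz, and Z.~Nutov. Combinatorial algorithms for capacitated network design. arXiv:1108.1176, 2011.
\bibitem[Jai01]{Jain01} K.~Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. \emph{Combinatorica}, 21(1):39--60, 2001.
\bibitem[Zel96]{Zel96} A.~Zelikovsky. Better approximation bounds for the network and Euclidean Steiner tree problems. Technical Report CS-96-06, University of Virginia, 1996.
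\bibitem[ZX26]{ZX26} J.~Zhao and M.~Xiao. A local-to-global approximation framework for covering disjointness-compliable set families. arXiv:2611.29237, 2026.
\end{thebibliography}
}

\appendix

\section{The Dynamic Program}

We use the following result of Dvo\v{r}\'ak and Sereni~\cite{DS20}. For all $h$ and $\alpha>0$ there is an $h'$ such that, in any vertex-weighted graph of treewidth at most $h$, one can delete at most an $\alpha$ fraction of the weight and leave treedepth at most $h'$. Recall that a connected graph has treedepth at most $i$ if deleting some vertex leaves components of treedepth at most $i-1$.

\begin{proof}[Proof of Lemma~\ref{lem:dp}]
The block $B$ is itself a replacement, of price at most $b_j$. So we need only consider replacements with at most $\Delta$ root hyperedges, and we enumerate these. Their vertices in $B$ and the boundary vertices are the \emph{roots}. There are at most $k\Delta+2$ roots. We must connect $V(B)$ so that every component without a root is null.

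\emph{The algorithm.} Call $S\subseteq V(B)$ \emph{narrow} if at most $h''$ edges of $B$ leave it, for a constant $h''$ determined below. There are polynomially many narrow sets. For narrow $S$ and $v\in S$, we compute a cheapest way to derive $(S,v)$ by the following rules, using only narrow sets.
\begin{itemize}[nosep]
\item $(\{v\},v)$ is free.
\item Given $(S_1,v_1),\dots,(S_m,v_m)$ with disjoint sets and $m\le k$, buy the edge or hyperedge $\{v_1,\dots,v_m\}$ and obtain $(\bigcup S_i,v_1)$.
\item Given $(S_1,v_1)$ and $(S_2,v_2)$ with disjoint sets and $S_2$ null, obtain $(S_1\cup S_2,v_1)$.
\end{itemize}
By induction, in a derivation of $(S,v)$ all components that avoid $v$ are null. We return a cheapest partition of $V(B)$ into derived pairs $(S,v)$, one for each root $v$.

Now fix a $\sigma$-local replacement. Let $\mathcal E$ be its non-root hyperedges, and $\tilde p$ their nominal prices. To \emph{flatten} a hyperedge $e$ is to replace it by the edges of $T[e]$. This preserves feasibility and costs at most $\sigma\tilde p(e)$.

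\emph{Bounding the overlap.} While some subfamily has a larger nominal price than the weight of the union of its subtrees, flatten it. Afterwards, for each $e$, the hyperedges of no larger rank whose subtrees meet $T[e]$ have nominal price at most $\sigma\tilde p(e)$.

Let $m(e')$ be the number of hyperedges of no smaller rank whose subtrees meet $T[e']$. Summing over $e$ gives $\sum_{e'}m(e')\tilde p(e')\le\sigma\tilde p(\mathcal E)$. Flatten all $e'$ with $m(e')>h:=2\sigma^2/\nu$, at a cost of at most $\frac\nu2\tilde p(\mathcal E)$. Now each vertex lies in at most $h$ subtrees, as we see by considering the one of least rank.

The intersection graph of the subtrees thus has treewidth less than $h$. Apply~\cite{DS20} with $\alpha=\nu/(2\sigma)$, and flatten the deleted hyperedges. This costs at most another $\frac\nu2\tilde p(\mathcal E)$, and leaves treedepth at most $h'$.

\emph{A spanning tree.} Represent each remaining hyperedge by a star on its vertices. Call the star edges and the chosen edges of $B$ \emph{solution edges}. Starting from $B$, we insert the star edges one at a time. If the resulting cycle has an edge that is not a solution edge, we delete it. Otherwise we discard the new edge. The final tree $B'$ has bounded degree, and its solution edges have the same components as the solution.

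We choose the order of insertion so that each fundamental cut of $B'$ contains at most $2^{kh'}$ edges of $B$. Consider a connected family of treedepth $i$, and set aside a member whose deletion lowers the treedepth. The remaining components span vertex-disjoint subtrees of $B$. By induction we process each inside its own subtree, with the bound $2^{k(i-1)}$. Then we insert the fewer than $k$ edges of the member set aside. After an exchange, each fundamental cut is the symmetric difference of at most two old ones. So each insertion at most doubles the bound.

\emph{The derivation.} While two roots are connected in $B'$, delete an edge on their path, choosing one that is not a solution edge if possible. Each resulting tree contains exactly one root. Solution components without a root are unchanged.

Derive each tree from its leaves up to its root. Use the second rule for each chosen edge of $B$ and for what remains of each star; the price of a hyperedge does not increase when vertices are removed. Use the third rule for every other edge, since the set below it is a union of null components.

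Every set in this derivation is left by a bounded number of edges of $B'$. Each edge of $B$ leaving it lies in the fundamental cut of one of them. So all these sets are narrow for a suitable constant $h''$.
\end{proof}

\end{document}
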